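\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\NE}{\mathrm{NE}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[Ergodicity of analytic group actions on the circle]{Two-point motions and ergodicity of minimal analytic group actions on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely generated group of real-analytic circle diffeomorphisms that acts minimally is ergodic with respect to Lebesgue measure. This is the analytic case of a conjecture of Ghys and Sullivan.

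If such a group preserves no probability measure and has a non-expandable point, we show that it is virtually free. This rules out the one-ended groups left open by earlier work. Together with a theorem of Deroin it shows that a locally discrete minimal group without invariant measure is virtually free or is a cocompact lattice in a finite cover of $\mathrm{PSL}_2(\mathbb R)$.

The new step concerns the two-point motion of points with bounded derivatives, and needs only $C^{2+\alpha}$ regularity. In that generality it shows that a minimal action without invariant measure has finitely many non-expandable points.
\end{abstract}

\maketitle

\section{Introduction}

This article studies groups of circle diffeomorphisms by following two orbits at once. Let $S^1=\mathbb R/\mathbb Z$, and let $\{f_1,\ldots,f_M\}$ be a finite set of orientation preserving diffeomorphisms of $S^1$ that is closed under taking inverses. The compositions
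\[
f^n_\omega=f_{\omega_{n-1}}\circ\cdots\circ f_{\omega_0},\qquad \omega_j\in\{1,\ldots,M\},\quad n\ge0,
\]
form a group $G$. We call $G$ \emph{minimal} if all its orbits are dense, and \emph{ergodic} if every invariant Borel set has Lebesgue measure $0$ or $1$. Ghys and Sullivan conjectured in the 1980s that, for maps of class $C^2$, minimality implies ergodicity; see \cite{DKN09,DKN18} for the history.

The difficulty comes from the set of \emph{non-expandable points}
\[
\NE=\{x\in S^1\,;\,g'(x)\le1\text{ for all }g\in G\}.
\]
An analytic group $G$ is \emph{locally discrete} if no sequence in $G\setminus\{\id\}$ converges to the identity in the $C^1$ topology on an open arc. Our first result settles the conjecture for analytic maps.

\begin{theorem}\label{t:main}
Let $f_1,\ldots,f_M$ be real-analytic and let $G$ be minimal. Then $G$ is ergodic. Moreover, one of the following holds.
\begin{itemize}
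\item[(i)] $G$ preserves a probability measure. It is then topologically conjugate to a group of rotations.
\item[(ii)] $G$ preserves no probability measure and $\NE=\emptyset$. If $G$ is locally discrete, it is analytically conjugate to a cocompact lattice in a finite cover of $\mathrm{PSL}_2(\mathbb R)$.
\item[(iii)] $G$ preserves no probability measure and $\NE\ne\emptyset$. Then $G$ is locally discrete and virtually free, $\NE$ is finite, and each point of $\NE$ is fixed by an element of $G\setminus\{\id\}$.
\end{itemize}
\end{theorem}

Only the third case is new. We review what was known in each of them.

\begin{description}[leftmargin=1.5em]
\item[\underline{Invariant measure}] Ergodicity follows from the theorem of Katok and Herman on a single diffeomorphism with irrational rotation number \cite{Her,KH}.

\item[\underline{$\NE=\emptyset$}] Ergodicity follows from Sullivan's method of enlarging a neighborhood of a density point with bounded distortion; see \cite{DKN09}. The description of the locally discrete groups is due to Deroin \cite{Der}.

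\item[\underline{$\NE\ne\emptyset$}] The model is $\mathrm{PSL}_2(\mathbb Z)$. Deroin, Kleptsyn and Navas \cite{DKN09} derived ergodicity from their property $(\star)$, which for analytic groups says that non-expandable points have nontrivial stabilizers. This property has been proved under assumptions on the abstract group: for virtually free groups by the same authors \cite{DKN18}, for one-ended finitely presented groups with bounded torsion by Filimonov and Kleptsyn \cite{FK}, and for groups with infinitely many ends by Alvarez et al.\ \cite{A}. To our knowledge it had remained open for general one-ended groups. We prove that one-ended groups do not occur in this case, so that \cite{A} always applies.
\end{description}

Our second result, from which the first is derived, is about the two-point maps $(x,y)\mapsto(f_i(x),f_i(y))$. We identify a pair of distinct points with the positively oriented open arc $I=(x,y)$ and write $|I|$ for its length. Define the \emph{weight} of a point by
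\begin{equation}\label{e:m}
m(x)=\Big(\sup_{g\in G}g'(x)\Big)^{-1}\in[0,1].
\end{equation}
Thus $\NE=\{m=1\}$, and $P=\{m>0\}$ is the set of points with bounded derivatives. Let $\cA$ be the set of arcs with both endpoints in $P$. The \emph{normalized length} of $I=(x,y)\in\cA$ is
\begin{equation}\label{e:ell}
\ell(I)=\frac{|I|}{\sqrt{m(x)m(y)}}\ \ge\ |I|.
\end{equation}

\begin{theorem}\label{t:main2}
Let $f_1,\ldots,f_M$ be of class $C^{2+\alpha}$, $0<\alpha\le1$. Assume that $G$ is minimal and preserves no probability measure.
\begin{itemize}
\item[(i)] The normalized length is bounded away from zero on $\cA$. The set $\NE$ is finite, and $P$ is the union of the orbits of its points.
\item[(ii)] For almost every $L>0$, only finitely many $I\in\cA$ satisfy $\ell(I)\le L<\ell(f_i(I))$ for some $i$.
\item[(iii)] There is an open arc $W$ with the following property. If some $I\in\cA$ with $I\subset W$ has trivial stabilizer, then $G$ has infinitely many ends.
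\end{itemize}
\end{theorem}

Part (i) is Theorem~\ref{t:sep} with Corollary~\ref{c:finite}, and the other parts are Theorems~\ref{t:trap} and~\ref{t:ends}. The finiteness of $\NE$ and the description of $P$ were known as consequences of $(\star)$ \cite{DKN09}. Here they are proved first, without any assumption on stabilizers or on the abstract group.

The problem is related to the work of Homburg and Kalle \cite{HK} on iterated function systems that preserve Lebesgue measure and have zero Lyapunov exponent. The conjecture is about such a system. Indeed, at the point $x$ apply $f_i$ with probability $f_i'(x)/(M+Mf_i'(x))$, and otherwise stay at $x$. This chain is reversible for Lebesgue measure, so its average exponent is zero, and its invariant sets are those of $G$. Homburg and Kalle compare the logarithmic distance of two orbits with the derivative cocycle up to a stopping level. They keep the pair near the diagonal by making the events that would release it summable, and discarding them by a Borel--Cantelli argument.

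Our argument resembles this scheme, though it uses none of their theorems. We need conclusions for every word $\omega$, so we choose the stopping level at random instead of the word. Several ingredients have earlier sources. For Fuchsian groups, \eqref{e:ell} is Penner's lambda length \cite{Pen} up to a constant factor. Its almost invariance is the standard estimate behind the Liouville cocycle; compare \cite{Nav}. Relating non-expandable points to ends is the strategy of \cite{FK,A}, which builds on work of Duminy.

Section~\ref{s:prelim} contains the distortion estimates and the results quoted from the literature. Section~\ref{s:2point} treats first small and then bounded normalized lengths, and concludes with Theorem~\ref{t:main}. Section~\ref{s:final} says what remains open, in particular the conjecture for non-analytic maps. Two lemmas that use analyticity are proved in Appendix~\ref{s:A}.

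\section{Weights and normalized lengths}\label{s:prelim}

Until the end of Section~\ref{s:trap} we work under the assumptions of Theorem~\ref{t:main2}, except in the quoted results of Section~\ref{s:quoted}.

\subsection{The normalized length is almost invariant}
The chain rule and \eqref{e:m} give
\begin{equation}\label{e:equiv}
m(g(x))=g'(x)\,m(x),\qquad g\in G.
\end{equation}
So $P$ and $\cA$ are invariant. By minimality, $P$ is dense unless it is empty.

\begin{lemma}\label{l:dist}
For each $g\in G$ there is a constant $C_g$ such that
\[
|\ln\ell(g(I))-\ln\ell(I)|\le C_g|I|^{1+\alpha},\qquad I\in\cA.
\]
\end{lemma}

\begin{proof}
Let $I=(x,y)$ have midpoint $c$. By \eqref{e:equiv},
\[
\frac{\ell(g(I))}{\ell(I)}=\frac{|g(I)|}{|I|}\cdot\frac1{\sqrt{g'(x)g'(y)}}.
\]
Since $\ln g'$ is of class $C^{1+\alpha}$, for $|t|\le|I|/2$ we have
\[
g'(c+t)=g'(c)\exp\big(bt+O(|I|^{1+\alpha})\big),
\]
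where $b=g''(c)/g'(c)$ is bounded. The terms $bt$ cancel in $g'(x)g'(y)$, and the mean of $e^{bt}$ over $|t|\le|I|/2$ is $\exp(O(|I|^2))$. Hence $\sqrt{g'(x)g'(y)}$ and $|g(I)|/|I|$ are both of the form $g'(c)\exp(O(|I|^{1+\alpha}))$.
\end{proof}

Let $C_0=\max_iC_{f_i}$. The inverse of a generator is a generator, so
\begin{equation}\label{e:step}
|\ln\ell(f_i(I))-\ln\ell(I)|\le C_0\min\{|I|,|f_i(I)|\}^{1+\alpha}.
\end{equation}
It will be essential that the exponent is larger than one.

\subsection{Hyperbolic fixed points}
By Sacksteder's theorem, in the form given in \cite{DKN07}, a group of $C^2$ circle diffeomorphisms that preserves no probability measure has an element with a hyperbolic fixed point. Fix $h\in G$ and $p\in S^1$ with $h(p)=p$ and $h'(p)>1$. Choose $0<\delta<1/4$ and $\theta<1$ with
\[
(h^{-1})'\le\theta\quad\text{on}\quad W=(p-\delta,p+\delta).
\]
Write $O$ for the orbit of $p$. It is dense. Since $m(p)=0$, it is disjoint from $P$.

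\begin{lemma}\label{l:hyp}
There are constants $K\ge1$ and $c_0>0$ such that the following holds for $I\in\cA$.
\begin{itemize}
\item[(a)] If $I\subset W$, then $K^{-1}\le\ell(h^{-n}(I))/\ell(I)\le K$ for all $n\ge0$.
\item[(b)] If $p\in I$, then $\ell(I)\ge c_0$, and $|h^n(I)|\ge\delta$ for all large $n$.
\end{itemize}
\end{lemma}

\begin{proof}
For $I\subset W$ we have $h^{-n}(I)\subset W$ and $|h^{-n}(I)|\le2\delta\theta^n$. Summing the bounds of Lemma~\ref{l:dist} for $h^{-1}$ gives (a).

Let $p\in I$. The inclusion $h^n(I)\subset W$ implies $|I|\le2\delta\theta^n$, so it holds for only finitely many $n\ge0$. For all other $n\ge0$ the arc $h^n(I)$ contains $p$ and leaves $W$, so $\ell(h^n(I))\ge|h^n(I)|\ge\delta$. This proves (b) if $I\not\subset W$. If $I\subset W$, take the largest $n$ with $h^n(I)\subset W$. Then (a) and Lemma~\ref{l:dist} give
\[
\ell(I)\ge K^{-1}\ell(h^n(I))\ge K^{-1}e^{-C_h}\ell(h^{n+1}(I))\ge K^{-1}e^{-C_h}\delta.\qedhere
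\]
\end{proof}

\subsection{Known results}\label{s:quoted}
The Cayley graph of $G$ has the edges $\{g,f_i\circ g\}$. The group has more than one end if some infinite set of vertices is joined to its infinite complement by finitely many edges. By Hopf's theorem \cite{Hop}, it is then virtually cyclic or has infinitely many ends.

The following three theorems are used only in the proof of Theorem~\ref{t:main}. In each of them, $G$ is a finitely generated minimal group of orientation preserving real-analytic circle diffeomorphisms that preserves no probability measure. Such a group has \emph{property $(\star)$} if every point of $\NE$ is fixed by an element of $G\setminus\{\id\}$. The fixed point is then isolated, as the definition in \cite{DKN09} requires. The property holds trivially if $\NE=\emptyset$.

\begin{theorem}[Deroin, Kleptsyn, Navas \cite{DKN09}]\label{t:DKN}
If $G$ has property $(\star)$, then $G$ is ergodic.
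\end{theorem}

\begin{theorem}[Alvarez et al.\ \cite{A}]\label{t:A}
If $G$ is locally discrete and has infinitely many ends, then $G$ has property $(\star)$ and is virtually free.
\end{theorem}

\begin{theorem}[Deroin \cite{Der}]\label{t:Der}
If $G$ is locally discrete and $\NE=\emptyset$, then $G$ is analytically conjugate to a cocompact lattice in a finite cover of $\mathrm{PSL}_2(\mathbb R)$, acting on the corresponding cover of the projective line.
\end{theorem}

\section{Two-point dynamics}\label{s:2point}

By \eqref{e:step}, the quantity $\ln\ell$ moves by very small steps while the two points are close. We ask which levels it can cross.

\subsection{Small normalized length (Separation)}

\begin{theorem}\label{t:sep}
There is $\ell_0>0$ such that $\ell(I)\ge\ell_0$ for all $I\in\cA$.
\end{theorem}

The idea is as follows. The steps in \eqref{e:step} cannot simply be added along a word, since the word may bring an arc close to the same position arbitrarily often. We therefore measure, at each point of $O$, the smallest normalized length of an arc around it. A generator can move this quantity across a level only by means of an arc that is nearly optimal. Nearly optimal arcs fall into few types, and each type accounts for a short interval of levels. The lengths of these intervals have a small sum, so there is a level that is never crossed.

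\begin{proof}[Proof of Theorem~\ref{t:sep}]
For $q\in O$ define
\[
\phi(q)=\inf\{\ell(I)\,;\,I\in\cA,\ q\in I\},
\]
with $\inf\emptyset=\infty$. By Lemma~\ref{l:hyp}(b), $\phi(p)\ge c_0$. Let $\varepsilon$ be the reciprocal of a large integer, so that
\begin{equation}\label{e:eps}
\varepsilon<\tfrac1{10},\qquad 2\varepsilon<c_0,\qquad \exp\big(C_0(2\varepsilon)^{1+\alpha}\big)\le\tfrac32.
\end{equation}
Call $t\in[\varepsilon,2\varepsilon]$ \emph{crossed} if $\phi(f_i(q))<t\le\phi(q)$ for some $q\in O$ and some $i$.

Suppose that some $t\in[\varepsilon,2\varepsilon]$ is not crossed. Then every generator maps $\{q\in O\,;\,\phi(q)\ge t\}$ into itself. This set contains $p$, so it equals $O$. Every arc contains a point of $O$, and the theorem follows with $\ell_0=\varepsilon$. It remains to find such a $t$.

\medskip
\noindent{\sc Witnesses.}
Let $t$ be crossed, with $q$ and $i$ as above. Choose $I\in\cA$ with $f_i(q)\in I$ and $\ell(I)<t$, and put $J=f_i^{-1}(I)$. Then $q\in J$ and $|I|<2\varepsilon$. From \eqref{e:step} and \eqref{e:eps} we get
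\begin{equation}\label{e:witness}
t\le\phi(q)\le\ell(J)<t\exp\big(C_0|J|^{1+\alpha}\big),\qquad \ell(J)\le3\varepsilon.
\end{equation}
We call $(q,J)$ a \emph{witness} for $t$.

The \emph{rank} of $x\in P$ is the integer $a\ge0$ with $2^{-a-1}<m(x)\le2^{-a}$. For each $a$, divide the circle into $2^{a+2}/\varepsilon$ half-open arcs of length $\varepsilon2^{-a-2}$. The \emph{cell} of a point of rank $a$ is the arc of this division that contains it. The \emph{type} of a witness $(q,J)$ with $J=(x,y)$ consists of the ranks $a,b$ of $x,y$ and of their two cells. By \eqref{e:witness},
\begin{equation}\label{e:D}
|J|\le D_{ab}:=3\varepsilon\,2^{-(a+b)/2}.
\end{equation}

In each comparison below, all points lie in an arc of length $4\varepsilon$, which we regard as a real interval. We claim that for a witness $(q,(x,y))$ and $x',y'\in P$,
\begin{equation}\label{e:side}
\begin{aligned}
&x'<q&&\text{if $x'$ has the same rank and cell as $x$,}\\
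&y'>q&&\text{if $y'$ has the same rank and cell as $y$.}
\end{aligned}
\end{equation}
Indeed, $x'\ne q$ because $O\cap P=\emptyset$. If $x'>q$, then $(x,x')$ contains $q$ and has normalized length at most $\varepsilon2^{-a-2}/2^{-a-1}=\varepsilon/2$. This contradicts $\phi(q)\ge\varepsilon$. The proof for $y'$ is the same.

\medskip
\noindent{\sc The levels of one type.}
Let $(q,J)$ and $(q',J')$ be witnesses of the same type, for $t$ and $t'$. By \eqref{e:side}, $q\in J'$. So \eqref{e:witness} and \eqref{e:D} give
\[
t\le\phi(q)\le\ell(J')<t'\exp\big(C_0D_{ab}^{1+\alpha}\big).
\]
The same holds with $t$ and $t'$ exchanged. Hence the numbers $\ln t$ that have a witness of a given type form a set of diameter at most $C_0D_{ab}^{1+\alpha}$.

\medskip
\noindent{\sc The number of types.}
Fix ranks $a\le b$. There are $2^{a+2}/\varepsilon$ possible cells for the left endpoint. Let $(q,(x,y))$ and $(q',(x',y'))$ be witnesses with these ranks and the same left cell. By \eqref{e:D} and \eqref{e:side},
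\[
y'\le x'+D_{ab}<q+D_{ab}<y+D_{ab},
\]
and in the same way $y<y'+D_{ab}$. So once the left cell is given, the number of possible right cells is at most
\[
\frac{D_{ab}}{\varepsilon2^{-b-2}}+2\le14\cdot2^{(b-a)/2}.
\]
Thus at most $56\,\varepsilon^{-1}2^{(a+b)/2}=168/D_{ab}$ types with ranks $a,b$ occur. For $a>b$ we fix the right cell first and obtain the same bound.

\medskip
\noindent{\sc Summation.}
The set $\{\ln t\,;\,t\text{ is crossed}\}$ has outer measure at most
\[
\sum_{a,b\ge0}\frac{168}{D_{ab}}\,C_0D_{ab}^{1+\alpha}=\frac{168\,C_0(3\varepsilon)^\alpha}{(1-2^{-\alpha/2})^2}.
\]
For small $\varepsilon$ this is less than $\ln2$, the length of $[\ln\varepsilon,\ln(2\varepsilon)]$. So some $t\in[\varepsilon,2\varepsilon]$ is not crossed.
\end{proof}

\begin{corollary}\label{c:finite}
Distinct points of weight at least $\eta>0$ are at distance at least $\ell_0\eta$. The set $\NE$ is finite, and every orbit in $P$ meets $\NE$.
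\end{corollary}

\begin{proof}
The first claim follows from Theorem~\ref{t:sep} and \eqref{e:ell}. It shows that $\{m\ge1/2\}$ is finite, and this set contains $\NE$. For $x\in P$ we have $\sup_gm(g(x))=1$ by \eqref{e:equiv}. As $\{m\ge1/2\}$ is finite, the supremum is attained.
\end{proof}

\subsection{Bounded normalized length (Trapping)}\label{s:trap}

Write $\cA_L=\{I\in\cA\,;\,\ell(I)\le L\}$. We show that, for a typical level $L$, the two-point motion can leave $\cA_L$ from only finitely many arcs.

\begin{lemma}\label{l:sum}
For every $L>0$ we have $\sum_{I\in\cA_L}|I|^{1+\alpha}<\infty$.
\end{lemma}

\begin{proof}
An arc in $\cA_L$ whose endpoints have ranks $a\le b$, in either order, has length at most $L2^{-(a+b)/2}$. By Corollary~\ref{c:finite}, points of rank $a$ are at least $\ell_02^{-a-1}$ apart, and likewise for $b$. So there are $O(2^a)$ choices for the endpoint of rank $a$, and then $O(2^{(b-a)/2})$ choices for the other one. The constants depend only on $L$ and $\ell_0$. These arcs contribute $O(2^{-\alpha(a+b)/2})$ to the sum, which is summable over $a$ and $b$.
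\end{proof}

\begin{theorem}\label{t:trap}
For almost every $L>0$, there are only finitely many $I\in\cA_L$ such that $f_i(I)\notin\cA_L$ for some $i$.
\end{theorem}

\begin{proof}
Fix $R>0$ and consider $L\le R$. If $I\in\cA_L$ and $f_i(I)\notin\cA_L$, then $I\in\cA_R$, and \eqref{e:step} gives
\[
\ln L\in\big[\ln\ell(I),\ \ln\ell(I)+C_0|I|^{1+\alpha}\big].
\]
By Lemma~\ref{l:sum}, these intervals have summable lengths as $I$ ranges over $\cA_R$. By the Borel--Cantelli lemma, almost every value of $\ln L$ lies in only finitely many of them.
\end{proof}

Some words contract an arc and keep it in $\cA_L$, while others pull its endpoints apart. The two kinds of words are separated in the Cayley graph by a finite set.

\begin{theorem}\label{t:ends}
Suppose that some $I\in\cA$ with $I\subset W$ has trivial stabilizer in $G$. Then $G$ has infinitely many ends.
\end{theorem}

\begin{proof}
Choose $L\ge K\ell(I)$ for which Theorem~\ref{t:trap} holds, and put
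\[
E=\{g\in G\,;\,g(I)\in\cA_L\}.
\]
The map $g\mapsto g(I)$ is injective. So only finitely many edges of the Cayley graph join $E$ to its complement. By Lemma~\ref{l:hyp}(a), the set $E$ contains $h^{-n}$ for all $n\ge0$, and is therefore infinite.

By minimality there is $k\in G$ with $p\in k(I)$. The arcs $h^nk(I)$, $n\ge0$, are pairwise distinct, and by Lemma~\ref{l:hyp}(b) they have length at least $\delta$ for large $n$. By Lemma~\ref{l:sum}, the set $\cA_L$ contains only finitely many arcs of length at least $\delta$. So the complement of $E$ is infinite too, and $G$ has more than one end.

A virtually cyclic group is amenable and would preserve a probability measure on $S^1$. Hence $G$ has infinitely many ends.
\end{proof}

\subsection{Analytic maps (Ergodicity)}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose that $G$ preserves a probability measure. By minimality this measure has full support and no atoms, so its distribution function conjugates $G$ to a group of rotations. That group is finitely generated and infinite. Hence some element of $G$ has irrational rotation number. A $C^2$ diffeomorphism with irrational rotation number is ergodic with respect to Lebesgue measure \cite{Her,KH}, so $G$ is ergodic. This is case (i).

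Suppose from now on that there is no invariant probability measure. If $\NE=\emptyset$, then Theorems~\ref{t:DKN} and~\ref{t:Der} give ergodicity and the statement in (ii).

Finally let $\NE\ne\emptyset$. This set is finite by Corollary~\ref{c:finite}. By Lemma~\ref{l:discrete} the group is locally discrete, and by Lemma~\ref{l:arc} some $I\in\cA$ with $I\subset W$ has trivial stabilizer. By Theorem~\ref{t:ends}, $G$ has infinitely many ends. Theorem~\ref{t:A} now shows that $G$ is virtually free and has property $(\star)$, which proves (iii). Ergodicity follows from Theorem~\ref{t:DKN}.
\end{proof}

\section{Final remarks}\label{s:final}

\subsection{Exceptional minimal sets}
The separation argument also applies to actions that are not minimal.

\begin{proposition}
Let $f_1,\ldots,f_M$ be of class $C^{2+\alpha}$, and let $\Lambda$ be a Cantor set that is a minimal invariant set of $G$. Then $\NE\cap\Lambda$ is finite.
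\end{proposition}

\begin{proof}
By Sacksteder's theorem \cite{Sac}, the hyperbolic fixed point $p$ can be chosen in $\Lambda$. Its orbit $O$ is dense in $\Lambda$. The proof of Theorem~\ref{t:sep} used minimality only to find a point of $O$ in a given arc. It therefore gives $\ell(I)\ge\ell_0$ for all $I\in\cA$ that meet $\Lambda$. If $\NE\cap\Lambda$ were infinite, three of its points would lie in an arc shorter than $\ell_0$. The outer two would bound an arc $I$ that meets $\Lambda$ and has $\ell(I)=|I|<\ell_0$.
\end{proof}

\subsection{Maps that are not analytic}
We do not settle the conjecture for smooth maps. For maps of class $C^{2+\alpha}$, Theorem~\ref{t:main2} confines the obstruction to expansion to finitely many points. Beyond that, the proof uses analyticity in Theorem~\ref{t:A} and to find an arc with trivial stabilizer. For smooth groups, Theorem~\ref{t:trap} yields finite cuts in the Schreier graph of an arc, which need not come from ends of the group. For maps of class $C^2$, even the sums in Theorem~\ref{t:sep} and Lemma~\ref{l:sum} are no longer controlled.

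\appendix

\section{Local discreteness and stabilizers}\label{s:A}

In this appendix $G$ is analytic and minimal, preserves no probability measure, and has $\NE\ne\emptyset$. In particular $P$ is dense. The two lemmas rest on known rescaling arguments, due to Nakai \cite{Nak} and Rebelo \cite{Reb}; see also \cite{DKN18,A}. Corollary~\ref{c:finite} shortens them, so we include proofs. We use repeatedly that an element of $G\setminus\{\id\}$ has finitely many fixed points.

\begin{lemma}\label{l:discrete}
The group $G$ is locally discrete.
\end{lemma}

\begin{proof}
Put $\mu=h'(p)$. Each $q\in O$ is fixed by a conjugate $h_q$ of $h$. By Koenigs' theorem, arbitrarily small neighborhoods of $q$ carry an analytic coordinate $u\in(-2,2)$ in which $q=0$ and $h_q^{-1}(u)=u/\mu$.

We first prove the following claim: if $g_n\in G$ converges to the identity in $C^1$ near a point $q\in O$, then $g_n(q)=q$ for large $n$. Otherwise, pass to a subsequence with $g_n(q)\ne q$, and take a coordinate as above inside the arc of convergence. Fix $x\in P$ with $|u(x)|<1$, and let $\eta>0$ be small. For large $n$ there is $k_n\ge0$ with
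\[
\eta\le\mu^{k_n}|g_n(0)|<\mu\eta.
\]
On $[-1,1]$ the element $\tilde g_n=h_q^{k_n}g_nh_q^{-k_n}$ is given by $u\mapsto\mu^{k_n}g_n(\mu^{-k_n}u)$, and its derivative tends uniformly to $1$. So for large $n$, in this coordinate,
\[
\eta/2\le|\tilde g_n(x)-x|\le2\mu\eta.
\]
By \eqref{e:equiv} we also have $m(\tilde g_n(x))\ge m(x)/2$, if $\eta$ is small and $n$ is large. Since $\eta$ is arbitrary, this contradicts Corollary~\ref{c:finite}. The claim is proved.

Now let $g_n\to\id$ in $C^1$ on an open arc. Choose $q\in O$ and a coordinate around $q$ inside this arc, and a second point $q'\in O$ with $0<u(q')<1$.

Every $g\in G$ that fixes $q$ commutes with $h_q$. To see this, note that the commutator $b$ of $g$ and $h_q$ fixes $q$ with derivative $1$. Hence $h_q^nbh_q^{-n}\to\id$ in $C^1$ on $[-1,1]$. By the claim, applied at $q'$, the map $b$ fixes $h_q^{-n}(q')$ for all large $n$. So $b=\id$.

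For large $n$ the claim shows that $g_n$ fixes both $q$ and $q'$. It then commutes with $h_q$ and fixes all points $h_q^{-k}(q')$, $k\ge0$. Therefore $g_n=\id$.
\end{proof}

\begin{lemma}\label{l:arc}
There is an arc $I\in\cA$ with $I\subset W$ whose stabilizer is trivial.
\end{lemma}

\begin{proof}
Take $x\in P\cap W$ and let $S$ be its stabilizer. By \eqref{e:equiv}, all elements of $S$ have derivative $1$ at $x$. We show that $S$ is abelian.

Suppose that $a\in S$ fails to commute with another element of $S$, and let $b\ne\id$ be their commutator. In a coordinate centered at $x$, write $a(u)=u+cu^r+O(u^{r+1})$ with $c\ne0$ and $r\ge2$. Modulo $u^{r+1}$, the germ $a$ commutes with every germ tangent to the identity. So $b(u)=u+O(u^{r+1})$. After replacing $a$ by its inverse if necessary, there is $v>0$ with $0<a(u)<u$ on $(0,v]$.

Put $J=[a^2(v),v]$. The intervals $a^n(J)$, $n\ge0$, have total length at most $2v$. The usual distortion estimate then shows that the functions $\ln(a^n)'$ are Lipschitz on $J$, uniformly in $n$. Let $J'$ be a compact interval in $(a(v),v)$. For $u\in J'$ we have $[a(u),u]\subset J$. Hence, uniformly on $J'$,
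\[
|b(a^n(u))-a^n(u)|=o\big(|a^{n+1}(u)-a^n(u)|\big)=o\Big(\min_J\,(a^n)'\Big).
\]
It follows that $u_n=a^{-n}ba^n(u)$ tends to $u$ and that
\[
(a^{-n}ba^n)'(u)=b'(a^n(u))\,\frac{(a^n)'(u)}{(a^n)'(u_n)}\longrightarrow1,
\]
both uniformly on $J'$. This contradicts Lemma~\ref{l:discrete}, so $S$ is abelian.

If $S$ is trivial, take $I=(x,y)$ for any $y\in P\cap W$ to the right of $x$. Otherwise fix $a\in S\setminus\{\id\}$. For each $b\in S\setminus\{\id\}$, the map $a$ permutes the finitely many fixed points of $b$. It preserves their cyclic order and fixes $x$, so it fixes all of them. Choose $y\in P\cap W$ to the right of $x$ with $a(y)\ne y$. Then no element of $S\setminus\{\id\}$ fixes $y$, and $I=(x,y)$ has trivial stabilizer.
\end{proof}

\end{document}
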